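\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\wk}[1]{[#1]_{\mathrm{w}}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{defn}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{mainthm}{Theorem}

\title[Endpoint interpolation of Sobolev and Hardy spaces]{Endpoint interpolation of Sobolev spaces with mixed derivatives and of Hardy spaces on the polydisc}
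\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a finite set $S$ of multi-indices, let $\dot W^{S,p}$ be the space of distributions whose derivatives indexed by $S$ lie in $L^p$. We determine exactly when these spaces interpolate between $p=1$ and $p=\infty$. This happens if and only if the canonical Sobolev projection is of weak type $(1,1)$, and if and only if the faces of the convex hull of $S$ satisfy a sign condition. When the condition fails, no method of interpolation produces $\dot W^{S,p}$. The same obstruction shows that Jones's interpolation theorem for Hardy spaces is false on the polydisc in every dimension $n\ge4$: there is a linear operator that is bounded on $H^1$ and on $H^\infty$ but on no $H^p$ in between.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Many scales of function spaces are cut out of the Lebesgue scale by a linear constraint. A Sobolev space is a space of gradients, and a Hardy space consists of functions with one-sided spectrum. For $1<p<\infty$ a singular integral projects $L^p$ onto the constrained subspace, and so the scale interpolates. The projection is unbounded at $p=\infty$. There interpolation becomes a question about truncation: can a function obeying the constraint be approximated efficiently by bounded functions that also obey it?

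Stevenson and Tice \cite{ST} developed real interpolation for seminormed spaces and applied it to the couple $(L^p,\dot W^{1,p})$ with $p$ fixed. Their frequency space descriptions rest on singular integrals and are confined to $1<p<\infty$. We use their seminormed framework, let $p$ vary, and study the endpoint.

For the classical Sobolev spaces, DeVore and Scherer \cite{DS} proved that
\begin{equation}\label{DS}
(W^{k,1},W^{k,\infty})_{1-1/p,p}=W^{k,p}.
\end{equation}
The real method is the right one here, since Curc\u a \cite{Cur} showed that the analogue for the complex method is false in dimension at least two. Bourgain \cite{Bou} derived \eqref{DS} from the fact that the projection onto gradients is a Calder\'on--Zygmund operator; see \cite{Moy} for a recent extension of this method. For a space defined by an arbitrary list of derivatives, the projection is in general a multiparameter singular integral. Berkson, Bourgain, Pe\l czy\'nski, and Wojciechowski \cite{BBPW} studied when it is of weak type $(1,1)$. For lists closed under passing to lower derivatives, they settled the cases of order two and of dimension two.

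For Hardy spaces in one variable, Jones \cite{Jon} proved that
\begin{equation}\label{Jones}
(H^1,H^\infty)_{1-1/p,p}=H^p.
\end{equation}
On the polydisc of dimension $n$ the scale interpolates between finite exponents \cite{Xu}. Kislyakov and Xu \cite{KX} proved \eqref{Jones} for $n=2$, even though the projection is then not of weak type $(1,1)$. Whether \eqref{Jones} holds for $n\ge3$ has, to our knowledge, been open since their work; see the survey \cite{Kis}.

\subsection{Primary results and discussion}
Let $S\subset\N^n$ be finite and nonempty, and write $D_Su=(\partial^\alpha u)_{\alpha\in S}$. We define
\[
\dot W^{S,p}=\{u\in\mathscr D'(\R^n): D_Su\in L^p(\R^n;\C^S)\},
\]
with seminorm $\norm{D_Su}_p$. The inhomogeneous spaces are those with $0\in S$. The \emph{canonical projection} $P$ is the Fourier multiplier whose symbol $\mathbf m(\xi)$ is the orthogonal projection of $\C^S$ onto the vector $((\ii\xi)^\alpha)_{\alpha\in S}$.

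\begin{defn}[Monotone sets]
Let $\Gamma$ be a face of the polytope $\conv S$, possibly the polytope itself. An index $i$ is \emph{active} on $\Gamma$ if the $i$th coordinate is not constant on $\Gamma$. A vector $v\in\R^n$ is \emph{normal} to $\Gamma$ if $\alpha\mapsto v\cdot\alpha$ is constant on $\Gamma$. We call $S$ \emph{monotone} if no face has a normal $v$ and active indices $a,b$ with $v_a>0>v_b$.
\end{defn}

Our first result gives the exact range of validity of the DeVore--Scherer theorem. It also solves the weak type problem of \cite{BBPW} in all orders and dimensions.

\begin{mainthm}[Proved in Section \ref{sec:char}]\label{thm1}
The following are equivalent.
\begin{enumerate}
\item $S$ is monotone.
\item $P$ is of weak type $(1,1)$.
\item For all $1\le p_0<p<\infty$ we have $(\dot W^{S,p_0},\dot W^{S,\infty})_{1-p_0/p,\,p}=\dot W^{S,p}$, with equivalent seminorms.
\item For some $1\le p_0<p<\infty$, the space $\dot W^{S,p}$ is an interpolation space for $(\dot W^{S,p_0},\dot W^{S,\infty})$.
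\end{enumerate}
\end{mainthm}

The sets $\{\abs\alpha=k\}$, $\{\abs\alpha\le k\}$, and $\{0,\dots,k\}^n$ are monotone. In contrast, the space on $\R^3$ with norm
\[
\norm u_p+\norm{\nabla u}_p+\norm{\partial_1\partial_2u}_p
\]
does not interpolate, because $(1,-1,0)$ is normal to the edge joining $(1,1,0)$ and $(0,0,1)$. Neither does the space on $\R^2\times\R^2$ with seminorm $\norm{\nabla_x\nabla_yu}_p$.

Our second result answers the question on Hardy spaces in the negative. Even the Riesz--Thorin theorem fails.

\begin{mainthm}[Proved in Section \ref{sec:hardy}]\label{thm2}
Let $n\ge4$ and $H^p=H^p(\T^n)$.
\begin{enumerate}
\item If $1\le p_0<p<\infty$, then $H^p$ is not an interpolation space for $(H^{p_0},H^\infty)$. In particular, \eqref{Jones} is false.
\item There is a linear operator that is bounded on $H^1$ and on $H^\infty$, but is not bounded from $H^q$ to $H^p$ for any $1<p,q<\infty$.
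\item For every $\lambda>0$ there is an analytic polynomial $f$ with $\int_{\T^n}e^{\abs f}\le6$ such that $\norm{f-\phi}_2\ge1/2$ for all $\phi\in H^\infty$ with $\norm\phi_\infty\le\lambda$.
\end{enumerate}
\end{mainthm}

Our construction needs four variables, and we do not settle the case $n=3$.

Both negative results come from one example, described in Section \ref{sec:obstruction}. It is a product of $N$ Fej\'er kernels multiplied by an average of $N$ characters, with $L^1$ norm at most $N^{-1/2}$. When its frequencies are placed along a hyperbola, the projection retains only one Fej\'er kernel for each character. What remains has size one in every $L^q$ with $q<\infty$. Riesz products along a hyperbola were used by Temlyakov \cite{Tem}, and the underlying geometry is that of Bohr's example for the strong maximal function (see \cite{Saks}).

Section \ref{sec:hardy} applies the example to the polydisc, and Section \ref{sec:sobolev} treats Sobolev spaces. For the positive part of Theorem \ref{thm1} we show that, in logarithmic coordinates, a mixed derivative of the symbol concentrates on finitely many rays. When $S$ is monotone, each ray contributes a one-parameter singular integral. Standard tools are stated in Appendix \ref{app}.

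\subsection{Conventions of notation}
Scalars are complex, $0\in\N$, and $\R^n_*=(\R\setminus\{0\})^n$. We write $\norm\cdot_p$ for the $L^p$ norm and $\br{\cdot,\cdot}$ for the $L^2$ pairing. Tori carry normalized Haar measure, and $H^p(\T^n)$ consists of the functions in $L^p(\T^n)$ with spectrum in $\N^n$. For $v,\xi\in\R^n$ we put $e^{v}\xi=(e^{v_i}\xi_i)_{i=1}^n$. The notation $a\lesssim b$ means $a\le Cb$, with $C$ independent of the functions and parameters that are being varied, and $a\asymp b$ means $a\lesssim b\lesssim a$.

The functional $\mathscr K$ and the spaces $(A_0,A_1)_{\theta,p}$ of a seminormed couple are given by the usual formulas, as in \cite[Section 2]{ST}. We call $A$ an \emph{interpolation space} for $(A_0,A_1)$ if $A_0\cap A_1\hookrightarrow A\hookrightarrow A_0+A_1$ and every linear operator on $A_0+A_1$ that is bounded on $A_0$ and on $A_1$ is bounded on $A$.

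For $m\in L^\infty(\R^n)$, let $\wk m\in[0,\infty]$ be the least $C$ such that $\abs{\{\abs{(m\hat u)^\vee}>\lambda\}}\le C\lambda^{-1}\norm u_1$ for all $u\in L^1\cap L^2$ and $\lambda>0$.

\section{An obstruction to endpoint interpolation}\label{sec:obstruction}

\subsection{An abstract criterion}
Let $X$ be a linear space of measurable functions on a measure space, with values in a finite dimensional Hilbert space. Assume that $X^q=X\cap L^q$ is closed in $L^q$ for $1\le q\le\infty$.

\begin{defn}[Obstructions]\label{obstruction}
An \emph{obstruction} for $X$ consists of sequences $f_N,g_N\in X^1\cap X^\infty$ such that the following hold uniformly in $N\ge1$, with $\delta=N^{-1/2}$.
\begin{enumerate}
\item $\norm{f_N}_2\gtrsim1$, and $\norm{f_N}_q\lesssim_q1$ for every $1\le q<\infty$.
\item $\abs{\br{\phi,f_N}}\lesssim\delta\norm\phi_\infty$ for all $\phi\in X^\infty$.
\item $\norm{g_N}_\infty\lesssim1$, $\norm{g_N}_1\lesssim\delta$, and $\norm{g_N}_2^2\gtrsim\delta$.
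\end{enumerate}
We allow the measure to be multiplied by a constant depending on $N$. This does not affect the norm of an operator on $X^q$.
\end{defn}

\begin{prop}[Obstructions rule out interpolation]\label{criterion}
Suppose that $X$ has an obstruction, and let $1\le p_0<p<\infty$. There are rank one operators $T_N$, uniformly bounded on $X^{p_0}$ and on $X^\infty$, such that $\norm{T_Nf_N}_p\to\infty$. Consequently, $X^p$ is not an interpolation space for $(X^{p_0},X^\infty)$.
\end{prop}

\begin{proof}
By item (3) and H\"older's inequality, $\norm{g_N}_r\asymp\delta^{1/r}$ for $1\le r<\infty$. Fix $0<\ep<1/p_0-1/p$ and $q=2+1/\ep$, and let $h=f_N\one_{\{\abs{f_N}\le\delta^{-\ep}\}}$. Item (1) gives
\[
\norm{f_N-h}_1\le\norm{f_N-h}_2^2\le\delta^{\ep(q-2)}\norm{f_N}_q^q\lesssim\delta
\qquad\text{and}\qquad
\norm h_{p_0'}\le\norm h_1+\norm h_\infty\lesssim\delta^{-\ep}.
\]
Define $T_N\phi=\delta^{\ep-1/p_0}\br{\phi,h}g_N$. The second estimate shows that $T_N$ is uniformly bounded on $X^{p_0}$. The first estimate and item (2) bound its norm on $X^\infty$ by $C\delta^{1+\ep-1/p_0}\le C$. For large $N$ we have $\br{f_N,h}=\norm{f_N}_2^2-\norm{f_N-h}_2^2\gtrsim1$, and hence
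\[
\norm{T_Nf_N}_p\gtrsim\delta^{\ep-1/p_0+1/p}\to\infty.
\]
If $X^p$ were an interpolation space, the closed graph theorem would bound the norm of an operator on $X^p$ by a constant times the larger of its two endpoint norms. This is impossible because $\norm{f_N}_p\lesssim1$.
\end{proof}

\subsection{The model polynomials}
Let $F_N(\omega)=\sum_{\abs k<N}(1-\abs k/N)\omega^k$ be the Fej\'er kernel on $\T$. It satisfies
\begin{equation}\label{fejer}
0\le F_N\le N,\qquad\norm{F_N}_1=1,\qquad\norm{F_N}_2^2=\frac{2N^2+1}{3N}.
\end{equation}
For $(\zeta,\omega)\in\T^N\times\T^N$ we define
\[
\mathsf G_N=\frac1N\sum_{j=1}^N\zeta_j\prod_{i=1}^NF_N(\omega_i)
\qquad\text{and}\qquad
\mathsf f_N=\frac1N\sum_{j=1}^N\zeta_jF_N(\omega_j).
\]
The monomials of $\mathsf G_N$ are $\zeta_j\omega^\ell$, where $\ell\in\Z^N$ and $\abs{\ell_i}<N$. We call such a monomial \emph{diagonal} if $\ell_i=0$ for all $i\ne j$.

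\begin{lem}[Size of the model polynomials]\label{model}
The polynomial $\mathsf f_N$ is the sum of the diagonal terms of $\mathsf G_N$, and
\[
\norm{\mathsf G_N}_1\le N^{-1/2},\qquad\norm{\mathsf f_N}_2^2>\frac23,\qquad\int_{\T^{2N}}e^{\abs{\mathsf f_N}}<6.
\]
\end{lem}

\begin{proof}
The first assertion holds because $F_N$ has constant term $1$. By \eqref{fejer} and orthogonality,
\[
\norm{\mathsf G_N}_1=N^{-1}\Big\lVert\sum_j\zeta_j\Big\rVert_1\le N^{-1/2}
\qquad\text{and}\qquad
\norm{\mathsf f_N}_2^2=N^{-1}\norm{F_N}_2^2>\frac23.
\]
The functions $a_j=F_N(\omega_j)/N$ are independent, take values in $[0,1]$, and have mean $1/N$. Since $\abs{\mathsf f_N}\le\sum_ja_j$ and $e^{a_j}\le1+(e-1)a_j$, the last integral is at most $(1+(e-1)/N)^N\le e^{e-1}<6$.
\end{proof}

To build an obstruction, we will substitute characters for $\zeta_j$ and $\omega_j$ so that the projection keeps the diagonal monomials and removes the others.

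\section{Hardy spaces on the polydisc}\label{sec:hardy}

\begin{prop}[An obstruction in four variables]\label{hardy}
Let $n\ge4$. For every $N\ge1$ there is an analytic polynomial $f_N$ on $\T^n$ such that $\norm{f_N}_2^2\ge2/3$, $\int e^{\abs{f_N}}\le6$, and
\[
\abs{\br{\phi,f_N}}\le2N^{-1/2}\norm\phi_\infty\quad\text{for all }\phi\in H^\infty(\T^n).
\]
\end{prop}

\begin{proof}
Fix $N$ and let $M$ be a large integer. For $1\le j\le N$ put $j'=N+1-j$, and define vectors in $\Z^4\subseteq\Z^n$ by
\[
\xi^j=M\,\big(M^{2j},\,M^{2j},\,M^{2j'},\,M^{2j'}\big),\qquad
\tau^j=\big(M^{2j},\,-M^{2j},\,M^{2j'},\,-M^{2j'}\big).
\]
Let $\pi:\T^n\to\T^{2N}$ be given by $\zeta_j=z^{\xi^j}$ and $\omega_j=z^{\tau^j}$. The first coordinates of these $2N$ vectors are distinct powers of $M$. Thus each nontrivial character of $\T^{2N}$ pulls back to a nontrivial character once $M$ is large, and so
\begin{equation}\label{equi}
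\int_{\T^n}\Phi\circ\pi\to\int_{\T^{2N}}\Phi\quad\text{as }M\to\infty,\text{ for every continuous }\Phi.
\end{equation}

The monomial $\zeta_j\omega^\ell$ pulls back to the character with frequency $\xi=\xi^j+\sum_i\ell_i\tau^i$. If the monomial is diagonal and $M\ge N$, then $\xi\in\N^n$. Suppose instead that $\ell_i\ne0$ for some $i>j$, and take the largest such $i$. Then
\[
\xi_1=\ell_iM^{2i}+O(M^{2i-1})\qquad\text{and}\qquad\xi_2=-\ell_iM^{2i}+O(M^{2i-1}),
\]
so one of these is negative for large $M$. If $\ell_i\ne0$ for some $i<j$, we take the smallest such $i$ and find in the same way that one of $\xi_3,\xi_4$ is negative.

Hence, for large $M$, the polynomial $f_N=\mathsf f_N\circ\pi$ is analytic and $\mathsf G_N\circ\pi-f_N$ has no frequency in $\N^n$. It follows that $\br{\phi,f_N}=\br{\phi,\mathsf G_N\circ\pi}$ for $\phi\in H^\infty$. All three estimates now follow from Lemma \ref{model} and \eqref{equi}.
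\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $g_N(z)=L^{-1}z_1^LF_L(z_1)$, where $L=\lceil N^{1/2}\rceil$. By Proposition \ref{hardy} and \eqref{fejer}, the sequences $f_N,g_N$ form an obstruction for $X=H^1$. Proposition \ref{criterion} gives the first item.

Let $\mathcal B$ be the Banach space of operators bounded on both $H^1$ and $H^\infty$. For $1<p<\infty$ the maps $\mathcal B\ni T\mapsto Tf_N\in H^p$ are bounded and linear, and their norms tend to infinity by Proposition \ref{criterion}. The Banach--Steinhaus theorem shows that $\sup_N\norm{Tf_N}_p=\infty$ for $T$ in a residual subset of $\mathcal B$. Some $T$ therefore has this property for every $p=1+1/k$ with $k\ge1$ an integer, and hence for every $p>1$. Since $(f_N)$ is bounded in each $H^q$ with $q<\infty$, the second item follows.

Finally, if $\phi\in H^\infty$ and $\norm\phi_\infty\le\lambda$, then
\[
\norm{f_N-\phi}_2\ge\norm{f_N}_2-\frac{\abs{\br{\phi,f_N}}}{\norm{f_N}_2}\ge\frac45-3\lambda N^{-1/2}.
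\]
Taking $N$ large proves the third item.
\end{proof}

\section{Sobolev spaces with mixed derivatives}\label{sec:sobolev}

\subsection{Definitions and basic properties}
Write $\alpha\vee\beta$ for the coordinatewise maximum. In this section $X$ is the space of locally integrable fields $U:\R^n\to\C^S$ such that
\begin{equation}\label{compat}
\partial^{\alpha\vee\beta-\alpha}U_\alpha=\partial^{\alpha\vee\beta-\beta}U_\beta\quad\text{for all }\alpha,\beta\in S.
\end{equation}
Each $X^q=X\cap L^q$ is closed in $L^q$.

\begin{lem}[Potentials]\label{potentials}
There is a linear map $U\mapsto u$ from $X$ to $\mathscr D'(\R^n)$ such that $D_Su=U$.
\end{lem}

\begin{proof}
Fix $\varrho\in C_c^\infty(\R)$ with integral $1$. Let $J_iu$ be the antiderivative of $u\in\mathscr D'(\R^n)$ in $x_i$ whose integral against $\varrho(x_i)\dd x_i$ vanishes. Then $\partial_iJ_i$ is the identity, and operators in different variables commute. If $\gamma\ge\alpha$ for some $\alpha\in S$, put $U_\gamma=\partial^{\gamma-\alpha}U_\alpha$. This is independent of $\alpha$ by \eqref{compat}. Set
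\[
u=\sum_{\varnothing\ne A\subseteq S}(-1)^{\abs A-1}J^{\vee A}U_{\vee A}.
\]
For $\alpha\in S$ we have $\partial^\alpha J^\gamma U_\gamma=J^{\gamma\vee\alpha-\alpha}U_{\gamma\vee\alpha}$, which depends only on $\gamma\vee\alpha$. Thus in $\partial^\alpha u$ the terms of $A$ and $A\cup\{\alpha\}$ cancel whenever $\alpha\notin A\ne\varnothing$. The remaining term is $U_\alpha$.
\end{proof}

It follows that $D_S$ maps $\dot W^{S,q}$ onto $X^q$ and preserves seminorms and $\mathscr K$-functionals. Moreover, operators on the spaces $X^q$ lift to the spaces $\dot W^{S,q}$. It therefore suffices to prove Theorem \ref{thm1} with $X^q$ in place of $\dot W^{S,q}$.

Let $\mathscr S_*$ be the space of fields with Fourier transform in $C_c^\infty(\R^n_*;\C^S)$.

\begin{lem}[The canonical projection]\label{projection}
If $G\in\mathscr S_*$, then $PG\in X^1\cap X^\infty$, and $\br{U,PG}=\br{U,G}$ for all $U\in X^q$ and $1\le q\le\infty$. For $1<q<\infty$, the operator $P$ is a bounded projection of $L^q$ onto $X^q$.
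\end{lem}

\begin{proof}
On $\R^n_*$, condition \eqref{compat} says that $(\ii\xi)^{-\alpha}\hat U_\alpha$ is independent of $\alpha$, that is, $\mathbf m\hat U=\hat U$. This gives the first assertion. The entries of $\mathbf m$ are constant multiples of the functions
\begin{equation}\label{entry}
m(\xi)=\frac{\xi^{\alpha+\beta}}{\sum_{\gamma\in S}\xi^{2\gamma}},\qquad\alpha,\beta\in S,
\end{equation}
to which Lemma \ref{LP}(1) applies. The second assertion follows because $\mathscr S_*$ is dense in $L^q$ and in $L^{q'}$.
\end{proof}

\subsection{Necessity of the face condition}
We first put a failure of monotonicity into a convenient form.

\begin{lem}[A pair of vertices]\label{vertices}
If $S$ is not monotone, then there are a face $\Gamma$ of $\conv S$, a normal $v$ to $\Gamma$, indices $a,b$, and vertices $\alpha,\beta$ of $\Gamma$ such that
\[
v_a>0>v_b,\qquad\beta_a>\alpha_a,\qquad\beta_b>\alpha_b.
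\]
\end{lem}

\begin{proof}
Suppose that the direction of some edge has two nonzero entries of the same sign. Label its endpoints so that $\beta_a>\alpha_a$ and $\beta_b>\alpha_b$. We may then take this edge as $\Gamma$, with $v=(\beta_b-\alpha_b)e_a-(\beta_a-\alpha_a)e_b$.

Otherwise each edge direction has at most one positive and at most one negative entry. Let $\Gamma,v,a,b$ witness that $S$ is not monotone, and split the indices into sets $I_+,I_-,I_0$ according to the sign of $v_i$. Each edge direction of $\Gamma$ is orthogonal to $v$, so it is supported in one of these sets. The tangent cone of $\Gamma$ at each vertex is therefore a product of cones in $\R^{I_+}$, $\R^{I_-}$, and $\R^{I_0}$. A polytope is the intersection of its tangent cones at the vertices, so $\Gamma$ is a product as well. Since $a\in I_+$ and $b\in I_-$, one vertex $\alpha$ minimizes both of these coordinates and another vertex $\beta$ maximizes both. The inequalities are strict because $a$ and $b$ are active.
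\end{proof}

\begin{prop}[An obstruction for nonmonotone sets]\label{necessity}
If $S$ is not monotone, then $X$ has an obstruction.
\end{prop}

\begin{proof}
Take $\Gamma,v,a,b,\alpha,\beta$ from Lemma \ref{vertices}, let $\mathbf e\in\C^S$ be the basis vector indexed by $\alpha$, and fix $N$.

\emph{Step 1: the frequencies.} Choose $w\in\R^n$ such that $\Gamma$ is the set of maximizers of $\gamma\mapsto w\cdot\gamma$ on $\conv S$. Choose $y^0\in\R^n$ such that $\alpha$ is the only maximizer of $\gamma\mapsto y^0\cdot\gamma$ on $\Gamma$. Let $\kappa=y^0\cdot(\alpha-\beta)>0$, and rescale $v$ so that $v_a$ and $-v_b$ exceed $\kappa+1$. For $1\le j\le N$ put
\[
y^j=y^0+jv+Rw.
\]
Then $y^j\cdot(\alpha-\beta)=\kappa$. We fix $R$ so large that $\alpha$ is the only maximizer of $\gamma\mapsto y^j\cdot\gamma$ on $S$, for each $j$. For large real $M$ let
\[
\xi^j=\big(M^{y^j_1},\dots,M^{y^j_n}\big),\qquad\tau^j=M^{-1}\big(\xi^j_ae_a+\xi^j_be_b\big).
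\]
Define $\pi:\R^n\to\T^{2N}$ by $\zeta_j=e^{\ii\xi^j\cdot x}$ and $\omega_j=e^{\ii\tau^j\cdot x}$.

A monomial $\zeta_j\omega^\ell$ of $\mathsf G_N$ acquires the frequency $\xi=\xi^j+\sum_i\ell_i\tau^i$. The $a$th coordinates of our $2N$ vectors are distinct powers of $M$, and so are their $b$th coordinates. Hence $\abs{\xi_l}\asymp M^{z_l}$ for all $l$ as $M\to\infty$, where $z=y^j+Ae_a+Be_b$. Here $A=0$ if $\ell_i=0$ for all $i>j$, and $A>\kappa$ otherwise. Likewise $B=0$ if $\ell_i=0$ for all $i<j$, and $B>\kappa$ otherwise.

For a diagonal monomial $z=y^j$, so $\xi^\gamma/\xi^\alpha\to0$ for all $\gamma\in S\setminus\{\alpha\}$. For any other monomial $z\cdot(\beta-\alpha)\ge A+B-\kappa>0$, so $\xi^\alpha/\xi^\beta\to0$. Therefore, as $M\to\infty$,
\begin{equation}\label{select}
\mathbf m(\xi)\mathbf e\to\mathbf e\ \text{ for diagonal monomials},\qquad
\mathbf m(\xi)\mathbf e\to0\ \text{ for the others}.
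\end{equation}
We discard the countably many $M$ for which the vectors $\xi^j,\tau^j$ are linearly dependent over $\Z$.

\emph{Step 2: localization.} Fix $\eta\ne0$ with $\hat\eta\in C_c^\infty(\R^n)$ and $\abs\eta\le1$. Put $\eta_\ep(x)=\eta(\ep x)$, and compute all norms with the measure $\ep^n\dd x$. For $\xi\in\R^n_*$ we have
\begin{equation}\label{localize}
P\big(\eta_\ep e^{\ii\xi\cdot x}\mathbf e\big)-\eta_\ep e^{\ii\xi\cdot x}\mathbf m(\xi)\mathbf e\to0\quad\text{in }L^1\text{ and }L^\infty\text{ as }\ep\to0,
\end{equation}
because $(\mathbf m(\xi+\ep\,\cdot)-\mathbf m(\xi))\hat\eta\to0$ in $C_c^\infty$. Moreover, for continuous $\Phi$ on $\T^{2N}$ and $r\in\{1,2\}$,
\begin{equation}\label{mean}
\int_{\R^n}\abs{\eta_\ep}^r\,(\Phi\circ\pi)\,\ep^n\dd x\to\int_{\R^n}\abs\eta^r\dd x\int_{\T^{2N}}\Phi.
\end{equation}
For characters $\Phi$ this follows from linear independence and the Riemann--Lebesgue lemma, and the general case follows by uniform approximation.

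Let $G=\eta_\ep\,(\mathsf G_N\circ\pi)\,\mathbf e$ and $f_N=PG$. Take first $M$ large and then $\ep$ small. Then $G\in\mathscr S_*$, and by \eqref{select} and \eqref{localize} the difference $f_N-\eta_\ep(\mathsf f_N\circ\pi)\mathbf e$ is as small as we like in $L^1$ and in $L^\infty$. By \eqref{mean} and Lemma \ref{model},
\[
\norm G_1\lesssim N^{-1/2},\qquad
\norm{\eta_\ep\,(\mathsf f_N\circ\pi)}_2\gtrsim1,\qquad
\norm{\eta_\ep\,e^{\abs{\mathsf f_N\circ\pi}}}_1\lesssim1,
\]
with constants depending only on $\eta$. The last two bounds give item (1) of Definition \ref{obstruction}. The first bound and Lemma \ref{projection} give item (2).

Finally, let $\xi=(1,\dots,1)$, $\ep'=N^{1/(2n)}\ep$, and $g_N=P(\eta_{\ep'}e^{\ii\xi\cdot x}\mathbf e)$. Since $\mathbf m(\xi)\mathbf e\ne0$, item (3) follows from \eqref{localize}, applied with $\ep'$, provided $\ep$ was taken small enough.
\end{proof}

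\subsection{The weak type estimate}
We now prove that the functions \eqref{entry} are weak type multipliers when $S$ is monotone. For the sake of an induction on $n$, in this subsection $S$ is a finite list in which repetitions are allowed.

Fix $\alpha,\beta\in S$. Let $O$ be the set of indices $i$ for which $\alpha_i+\beta_i$ is odd, let $E$ be its complement, and put $\partial_E=\prod_{i\in E}\partial_i$. For a function $\mu$ on $\R^n$ and $\xi\in\R^n_*$ we write
\[
\mu^\sharp(\xi)=\mu(\log\abs{\xi_1},\dots,\log\abs{\xi_n})\prod_{i\in O}\sgn\xi_i.
\]
The function \eqref{entry} is $m=\mu^\sharp$, where from now on
\begin{equation}\label{mu}
\mu(y)=\frac{e^{(\alpha+\beta)\cdot y}}{\sum_{\gamma\in S}e^{2\gamma\cdot y}}.
\end{equation}
A smooth function \emph{decays} on a subset of $\R^n$ if, for some $c>0$, it and each of its derivatives is $O(e^{-c\abs y})$ there. Let $\mathcal E$ be the space of functions that decay on $\R^n$.

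\begin{defn}[Admissible pairs]
Let $\sigma\in\mathcal E$, let $v$ be a unit vector, and let $I=\{i:v_i\ne0\}$. The pair $(\sigma,v)$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item The numbers $v_i$, $i\in I$, all have the same sign.
\item If $I\subseteq E$, then the integral of $\sigma$ in the variables $(y_i)_{i\in I}$ vanishes identically.
\end{enumerate}
\end{defn}

\begin{lem}[Concentration on rays]\label{rays}
If $S$ is monotone, then there are $\sigma_0\in\mathcal E$ and finitely many admissible pairs $(\sigma_l,v^l)$ such that
\begin{equation}\label{raydecomp}
\partial_E\mu(y)=\sigma_0(y)+\sum_l\int_0^\infty\sigma_l(y-tv^l)\dd t.
\end{equation}
\end{lem}

\begin{proof}
For a face $\Gamma$ containing $\alpha$ and $\beta$, define $\mu_\Gamma$ by \eqref{mu} with the sum restricted to $\gamma\in\Gamma$. For other faces let $\mu_\Gamma=0$.

Call $\Gamma$ \emph{full} if every index is active on it. If $\Gamma$ is not full, then $\partial_E\mu_\Gamma=0$. Indeed, if $i$ is inactive and $\alpha,\beta\in\Gamma$, then $i\in E$ and $\mu_\Gamma$ does not depend on $y_i$. If $\Gamma$ is full, then no normal to $\Gamma$ has entries of both signs. Every two dimensional subspace contains a vector with entries of both signs, so the normals to a full face span at most a line.

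For a unit vector $w$, let $\Gamma(w)$ be the face on which $\gamma\mapsto w\cdot\gamma$ is maximal. We claim that
\begin{equation}\label{local}
\mu-\mu_{\Gamma(w)}\text{ decays on a conic neighborhood of }w.
\end{equation}
Put $\theta_\gamma=e^{2\gamma\cdot y}/\sum_{\gamma'\in S}e^{2\gamma'\cdot y}$. Each derivative of $\theta_\gamma$ is $O(\theta_\gamma)$, and the analogous bound holds for $\mu=(\theta_\alpha\theta_\beta)^{1/2}$ and for $\mu_\Gamma$. If $\gamma\notin\Gamma(w)$, then $\theta_\gamma$ is exponentially small on a cone around $w$. This proves \eqref{local} when $\alpha$ or $\beta$ lies outside $\Gamma(w)$. In the remaining case we use the identity $\mu-\mu_{\Gamma(w)}=-\mu_{\Gamma(w)}\sum_{\gamma\notin\Gamma(w)}\theta_\gamma$.

Only finitely many unit vectors $v^l$ have $\Gamma(v^l)$ full, and none has entries of both signs. Let $\rho_l=\partial_E\mu_{\Gamma(v^l)}$, which is invariant under translation along $v^l$. If $w$ is a unit vector orthogonal to $v^l$, then the face of $\Gamma(v^l)$ on which $w\cdot\gamma$ is maximal has two independent normals, so it is not full. Applying \eqref{local} to the entries of $S$ in $\Gamma(v^l)$ and using compactness, we find that $\rho_l$ decays on $(v^l)^\perp$.

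Let $\chi\in C^\infty(\R)$ equal $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Set
\[
\sigma_l(y)=\chi'(y\cdot v^l)\rho_l(y),\qquad
\sigma_0(y)=\partial_E\mu(y)-\sum_l\chi(y\cdot v^l)\rho_l(y).
\]
Then $\sigma_l\in\mathcal E$ and \eqref{raydecomp} holds. The function $\chi(y\cdot v^l)\rho_l$ decays on a cone around any unit vector other than $v^l$. Together with \eqref{local}, this shows that $\sigma_0$ decays on a cone around every unit vector, so $\sigma_0\in\mathcal E$.

It remains to check the cancellation. Let $I$ be the support of $v^l$, and suppose that $I\subseteq E$. Write $y=(y',y'')$ and $v^l=(v',0)$ with $y',v'\in\R^I$, and fix $y''$. The function $\rho_l(\cdot,y'')$ is obtained by applying $\prod_{i\in I}\partial_i$ to a bounded function, so its integrals over coordinate boxes are bounded. Let $Q_T\subset\R^I$ be the box with opposite corners $0$ and $Tv'$. Since $\rho_l=\int_\R\sigma_l(\cdot-tv^l)\dd t$ and $\abs{\{t:y'+tv'\in Q_T\}}=T+O(\abs{y'})$, we have
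\[
\int_{Q_T}\rho_l(y',y'')\dd y'=T\int_{\R^I}\sigma_l(y',y'')\dd y'+O(1).
\]
Letting $T\to\infty$ shows that the integral on the right is zero.
\end{proof}

Next we attach a multiplier to each term of \eqref{raydecomp}. For $\sigma\in\mathcal E$ define
\[
\mathcal I\sigma(y)=(-1)^{\abs E}\int_{\{z_i>y_i\text{ for }i\in E\}}\sigma(z_E,y_O)\dd z_E,
\qquad\mathcal M\sigma=(\mathcal I\sigma)^\sharp,
\]
so that $\partial_E\mathcal I\sigma=\sigma$. For a set $J$ of indices, let $R_J$ be the operation of substituting $\xi_i=1$ for all $i\in J$.

\begin{lem}[The multiplier of a ray]\label{raymult}
Let $\sigma\in\mathcal E$, and let $J$ be any set of indices.
\begin{enumerate}
\item $R_J\mathcal M\sigma$ is the Fourier transform of a finite measure.
\item If $(\sigma,v)$ is admissible, then $h(\xi)=\int_0^\infty\mathcal M\sigma(e^{-tv}\xi)\dd t$ converges absolutely and is bounded on $\R^n_*$, and $\wk{R_Jh}<\infty$.
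\end{enumerate}
\end{lem}

\begin{proof}
By a \emph{bump of scale} $k\in\Z^n$ we mean a function $\prod_ib_i(e^{-k_i}\xi_i)$, where each $b_i$ is supported in $[-8,8]$ and has $C^3$ norm at most $1$.

Fix $\vartheta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Split $\sigma$ by a smooth partition of unity subordinate to the cubes $k+(-1,1)^n$, and expand each piece in a Fourier series. This gives
\[
\sigma(y)=\sum_{k,\ell\in\Z^n}c_{k,\ell}\prod_i\vartheta(y_i-k_i)e^{\ii\ell_i(y_i-k_i)},
\qquad\abs{c_{k,\ell}}\lesssim_Ae^{-c\abs k}(1+\abs\ell)^{-A}\text{ for all }A.
\]
The operator $\mathcal M$ acts on each factor separately. It produces a smooth function of $e^{-k_i}\xi_i$ that is constant near $0$, is supported in $[-8,8]$, and has $C^3$ norm $O((1+\abs{\ell_i})^3)$. After reindexing,
\begin{equation}\label{bumps}
\mathcal M\sigma=\sum_\nu c_\nu B_\nu,\qquad\sum_\nu\big(\abs{c_\nu}(1+\abs{k_\nu})\big)^{1/2}<\infty,
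\end{equation}
where $B_\nu$ is a bump of scale $k_\nu$. This proves the first item and shows that $\mathcal M\sigma$ extends continuously to $\R^n$.

Now let $(\sigma,v)$ be admissible. Write $\xi=(\xi',\xi'')$ and $v=(v',0)$ with $\xi',v'\in\R^I$, and factor $B_\nu(\xi)=B'_\nu(\xi')B''_\nu(\xi'')$. We have $\mathcal M\sigma(0,\xi'')=0$, by oddness if $I$ meets $O$ and by admissibility otherwise. Fix a tensor product $\varphi\in C_c^\infty(\R^I)$ with $\varphi(0)=1$, and let $\Psi_\nu=B'_\nu-B'_\nu(0)\varphi$. Then
\[
\mathcal M\sigma(\xi)=\sum_\nu c_\nu\Psi_\nu(\xi')B''_\nu(\xi'').
\]
We have $\abs{\Psi_\nu(\xi')}\lesssim\min\{1,e^{\abs{k_\nu}}\abs{\xi'}\}$, and $\Psi_\nu(\xi')=0$ for $\abs{\xi'}\ge Ce^{\abs{k_\nu}}$. As the entries of $v'$ have one sign, the derivative of $t\mapsto\log\abs{e^{-tv'}\xi'}$ is bounded away from zero. Hence
\begin{equation}\label{supbound}
\int_\R\abs{\Psi_\nu(e^{-tv'}\xi')}\dd t\lesssim1+\abs{k_\nu}.
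\end{equation}
So $h$ converges absolutely, is bounded, and equals $\sum_\nu c_\nu h_\nu(\xi')B''_\nu(\xi'')$, where $h_\nu(\xi')=\int_0^\infty\Psi_\nu(e^{-tv'}\xi')\dd t$.

We claim that $\wk{R_Jh_\nu}\lesssim1+\abs{k_\nu}$. If $I\subseteq J$, then $R_Jh_\nu$ is constant and \eqref{supbound} suffices. Otherwise, in the variables indexed by $I\setminus J$, the integrand of $R_Jh_\nu$ has the form $\hat\kappa_t(e^{-tv}\xi)$. Here $\hat\kappa_t$ is a combination, with bounded coefficients, of the unsubstituted factors of $B'_\nu$ and of $\varphi$. Therefore
\[
\norm{\kappa_t}_1\lesssim1,\qquad\norm{\nabla\kappa_t}_1+\norm{\abs x\kappa_t}_1\lesssim e^{\abs{k_\nu}}.
\]
The claim follows from \eqref{supbound}, Lemma \ref{CZ}, and items (2) and (3) of Lemma \ref{weak}. Finally, each $R_JB''_\nu$ is the Fourier transform of a measure of uniformly bounded variation. Thus \eqref{bumps} and Lemma \ref{weak} allow us to sum over $\nu$.
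\end{proof}

\begin{thm}[Weak type of the canonical projection]\label{weaktype}
If $S$ is monotone, then every function $m$ of the form \eqref{entry} satisfies $\wk m<\infty$.
\end{thm}

\begin{proof}
We induct on $n$. When $n=0$ the function $m$ is a constant.

Monotonicity passes to coordinate projections. Indeed, a face of the projected polytope is the image of a face of $\conv S$, its active indices are active on that face, and its normals extend by zeros to normals of that face. For $J\ne\varnothing$, the function $R_Jm$ is of the form \eqref{entry} for a projection of the list $S$. Thus $\wk{R_Jm}<\infty$ by the induction hypothesis and Lemma \ref{weak}(2).

Let $\Delta=\sum_{J\subseteq E}(-1)^{\abs J}R_J$. For any smooth $\rho$, the fundamental theorem of calculus gives $\Delta\rho^\sharp=(\mathcal A\partial_E\rho)^\sharp$, where $\mathcal A$ integrates from $0$ to $y_i$ in each variable $i\in E$. We apply $\mathcal A$ to \eqref{raydecomp} and use that $\mathcal M(\sigma(\cdot-tv))(\xi)=\mathcal M\sigma(e^{-tv}\xi)$. The result is
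\[
\Delta m=\Delta\mathcal M\sigma_0+\sum_l\Delta h_l,
\]
where $h_l$ is the multiplier attached to $(\sigma_l,v^l)$ in Lemma \ref{raymult}. That lemma shows that $\wk{\Delta m}<\infty$. Since $m-\Delta m$ is a finite combination of the $R_Jm$ with $J\ne\varnothing$, we conclude that $\wk m<\infty$.
\end{proof}

\subsection{Interpolation characterization}\label{sec:char}
We need one decomposition for each endpoint. The first holds for every $S$ and adapts the product Calder\'on--Zygmund decomposition of Chang and Fefferman \cite{CF}.

\begin{lem}[The lower endpoint]\label{lower}
Let $1<r<p<\infty$, $U\in X^r$, and $\lambda>0$. Then $U=V_0+V_1$, where $V_0\in X^1$, $V_1\in X^p$, and
\[
\norm{V_0}_1\lesssim\lambda^{1-r}\norm U_r^r,\qquad\norm{V_1}_p^p\lesssim\lambda^{p-r}\norm U_r^r.
\]
\end{lem}

\begin{proof}
We use the notation of Lemma \ref{LP}. Let $\phi$ be a tensor power of a mean zero function in $C_c^\infty(-1,1)$ whose Fourier transform has no zero with $1/2\le\abs\xi\le2$. Choose a tensor product $\psi$ with $\hat\psi\in C_c^\infty(\R^n_*)$ and $\sum_{k\in\Z^n}\hat\phi_k\hat\psi_k=1$ on $\R^n_*$. Let $\alpha(k)$ maximize $k\cdot\alpha$ over $S$, and define
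\[
\Phi_k=2^{-k\cdot\alpha(k)}D_S\phi_k,\qquad
\hat u_k=2^{k\cdot\alpha(k)}(\ii\xi)^{-\alpha(k)}\hat\psi_k\,\hat U_{\alpha(k)}.
\]
The component of $\Phi_k$ indexed by $\beta$ is $(\partial^\beta\phi)_k$ times a number in $(0,1]$. By Lemma \ref{LP}(2), the map $(w_k)\mapsto\sum_k\Phi_k*w_k$ is bounded from $L^q(\ell^2)$ to $X^q$ for $1<q<\infty$, and $\norm{(u_k)}_{L^r(\ell^2)}\lesssim\norm U_r$. By \eqref{compat} we have $\Phi_k*u_k=\phi_k*\psi_k*U$, and so $U=\sum_k\Phi_k*u_k$.

Let $Q_k=\prod_i[-2^{-k_i},2^{-k_i}]$ and $u_k^*(x)=\sup_{x+Q_k}\abs{u_k}$. The frequency localization of $u_k$ gives $u_k^*\lesssim M_{\mathrm s}u_k$. Hence $\Sigma=(\sum_k\abs{u_k^*}^2)^{1/2}$ satisfies $\norm\Sigma_r\lesssim\norm U_r$. Put $\Omega=\{\Sigma>\lambda\}$ and $\Omega_k=\{y:\abs{(y+Q_k)\cap\Omega}>\abs{Q_k}/2\}$, and let
\[
V_0=\sum_k\Phi_k*(u_k\one_{\Omega_k}),\qquad V_1=\sum_k\Phi_k*(u_k\one_{\Omega_k^c}).
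\]
The field $V_0$ satisfies $\norm{V_0}_r\lesssim\norm U_r$. It vanishes outside $\{M_{\mathrm s}\one_\Omega>1/2\}$, a set of measure at most $C\abs\Omega\lesssim\lambda^{-r}\norm U_r^r$. H\"older's inequality gives the first estimate.

For $y\notin\Omega_k$ we average the inequality $\abs{u_k(y)}\le u_k^*(x)$ over $x\in(y+Q_k)\setminus\Omega$. This gives $\abs{u_k(y)}\le2M_{\mathrm s}(u_k^*\one_{\Omega^c})(y)$. By Lemma \ref{LP}(3), $\norm{V_1}_p^p\lesssim\int_{\Omega^c}\Sigma^p\le\lambda^{p-r}\norm\Sigma_r^r$.
\end{proof}

At the upper endpoint we follow Bourgain \cite{Bou} in passing to a dual problem in $L^1$.

\begin{lem}[The upper endpoint]\label{upper}
Suppose that $P$ is of weak type $(1,1)$. Let $1<r<p<\infty$, $\lambda>0$, and $U\in X^p$ with $\norm U_p\le1$. Then $U=U_0+U_1$, where $U_0\in X^r$, $U_1\in X^\infty$, $\norm{U_0}_r^r\lesssim\lambda^{r-p}$, and $\norm{U_1}_\infty\lesssim\lambda$.
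\end{lem}

\begin{proof}
We have $1/p'=(1-r/p)+(r/p)/r'$. Thus for $G\in L^1\cap L^\infty$,
\[
\abs{\br{G,U}}=\abs{\br{PG,U}}\le\norm{PG}_{p'}\lesssim\norm{PG}_{L^{1,\infty}}^{1-r/p}\norm{PG}_{r'}^{r/p}\lesssim\lambda\norm G_1+\lambda^{1-p/r}\norm{PG}_{r'}.
\]
Apply the Hahn--Banach theorem on the subspace of pairs $(G,PG)$ in $L^1\oplus L^{r'}$. We obtain fields with $\norm{U_1}_\infty\lesssim\lambda$ and $\norm W_r\lesssim\lambda^{1-p/r}$ such that $\br{G,U}=\br{G,U_1}+\br{PG,W}$ for all such $G$. Therefore $U=PW+U_1$. The field $U_0=PW$ belongs to $X^r$ and obeys the stated bound, and $U_1=U-U_0$ satisfies \eqref{compat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Theorem \ref{weaktype} shows that (1) implies (2). Item (3) implies (4) because the real method produces interpolation spaces. Propositions \ref{necessity} and \ref{criterion} show that (4) implies (1).

Assume (2). We combine the last two lemmas by the iteration of Wolff \cite{Wol}. Let $1<r<p<\infty$, $\lambda>0$, and $U\in X^p$ with $\norm U_p\le1$. Split $U=U_0+U_1$ by Lemma \ref{upper}, and then split $U_0$ by Lemma \ref{lower} at height $\delta\lambda$. Then $\norm{V_1}_p^p\lesssim\delta^{p-r}$. For a small fixed $\delta$ we obtain
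\[
U=V_0+U_1+V_1,\qquad\norm{V_0}_1\lesssim\lambda^{1-p},\quad\norm{U_1}_\infty\lesssim\lambda,\quad\norm{V_1}_p\le\tfrac12.
\]
Repeat this with $2V_1$ in place of $U$, and sum the resulting geometric series in $X^1$ and in $X^\infty$. With $\lambda=t^{-1/p}$ we find that
\[
\mathscr K(t,U;X^1,X^\infty)\lesssim t^{1-1/p}\norm U_p\quad\text{for all }t>0.
\]
Together with H\"older's inequality, this shows that each $X^p$ is of class $1-1/p$ for the couple $(X^1,X^\infty)$, in the sense of Theorem \ref{reiteration}.

Now let $1\le p_0<p<\infty$. Choose $1<q_0<p<q_1<\infty$ and $\eta$ with $1/p=(1-\eta)/q_0+\eta/q_1$. Theorem \ref{reiteration} gives
\[
(X^{p_0},X^\infty)_{1-p_0/p,\,p}=(X^1,X^\infty)_{1-1/p,\,p}=(X^{q_0},X^{q_1})_{\eta,p}.
\]
By Lemma \ref{projection}, the last space is $P(L^{q_0},L^{q_1})_{\eta,p}=PL^p=X^p$. This proves (3).
\end{proof}

\appendix
\section{Standard tools}\label{app}

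\subsection{Harmonic analysis}
For $k\in\Z^n$ let $\varphi_k(x)=2^{k_1+\dots+k_n}\varphi(2^{k_1}x_1,\dots,2^{k_n}x_n)$. Let $M_{\mathrm s}$ be the maximal operator over all boxes with sides parallel to the axes.

\begin{lem}[Product Littlewood--Paley theory]\label{LP}
Let $1<q<\infty$.
\begin{enumerate}
\item If $m\in C^\infty(\R^n_*)$ and $\xi^\gamma\partial^\gamma m$ is bounded for every $\gamma\in\N^n$, then $m$ is a Fourier multiplier on $L^q$.
\item If $\varphi$ is a tensor product of mean zero Schwartz functions, then $u\mapsto(\varphi_k*u)_k$ is bounded from $L^q$ to $L^q(\ell^2)$, and $(u_k)\mapsto\sum_k\varphi_k*u_k$ is bounded from $L^q(\ell^2)$ to $L^q$.
\item $M_{\mathrm s}$ is bounded on $L^q(\ell^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
The first item is the Marcinkiewicz theorem \cite[Chapter IV]{St1}. The second follows by applying it to $\sum_k\pm\hat\varphi_k$ and using Khintchine's inequality and duality. The third is the Fefferman--Stein inequality \cite[Chapter II]{St2}, applied in each variable.
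\end{proof}

\begin{lem}[Operations on weak type multipliers]\label{weak}
The following hold for bounded multipliers.
\begin{enumerate}
\item $\wk{m\hat\nu}\le\wk m\norm\nu$ for every finite measure $\nu$.
\item Regarding $m$ as a function of additional variables does not increase $\wk m$.
\item If $m_j\to m$ boundedly almost everywhere, then $\wk m\le\liminf_j\wk{m_j}$.
\item $\wk{\sum_jm_j}^{1/2}\le\sum_j\wk{m_j}^{1/2}$ for uniformly convergent sums.
\end{enumerate}
\end{lem}

\begin{proof}
These follow, in order, from Young's inequality, Fubini's theorem, convergence in $L^2$, and splitting the height $\lambda$ into parts proportional to $\wk{m_j}^{1/2}$.
\end{proof}

\begin{lem}[One-parameter singular integrals]\label{CZ}
Let the entries of $v\in\R^n$ be nonzero and of one sign, let $A\ge2$, and let $0<T<\infty$. Suppose that $(\kappa_t)_{0\le t\le T}$ is a continuous family in $L^1(\R^n)$ with $\norm{\kappa_t}_1\le1$ and $\norm{\nabla\kappa_t}_1+\norm{\abs x\kappa_t}_1\le A$. Then $m(\xi)=\int_0^T\hat\kappa_t(e^{-tv}\xi)\dd t$ satisfies
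\[
\wk m\lesssim_v\norm m_\infty+\log A.
\]
\end{lem}

\begin{proof}
Let $\varrho(x)=\max_i\abs{x_i}^{1/\abs{v_i}}$ and $\delta=\min_i\abs{v_i}$. Let $K_t$ be the inverse Fourier transform of $\hat\kappa_t(e^{-tv}\cdot)$. For $y\ne0$ put $s=\varrho(e^{tv}y)=e^{\pm t}\varrho(y)$. If $C$ is large depending on $v$, a change of variables gives
\[
\int_{\{\varrho(x)>C\varrho(y)\}}\abs{K_t(x-y)-K_t(x)}\dd x\lesssim\min\{1,As^\delta,As^{-\delta}\}.
\]
Here the gradient bound is used for $s\le1$ and the moment bound for $s\ge1$. The integral of the right side in $t$ is $O(\log A)$. Thus the kernel of $m$ satisfies H\"ormander's condition for the quasimetric $\varrho(x-y)$, and the Calder\'on--Zygmund theorem \cite[Chapter I, Section 5]{St2} applies.
\end{proof}

\subsection{Real interpolation}
Let $(A_0,A_1)$ be a Banach couple. An intermediate Banach space $B$ is of \emph{class} $\theta\in[0,1]$ if $\mathscr K(t,a)\lesssim t^\theta\norm a_B$ for $a\in B$, and $\norm a_B\lesssim\norm a_{A_0}^{1-\theta}\norm a_{A_1}^\theta$ for $a\in A_0\cap A_1$. In particular, $A_0$ and $A_1$ are of class $0$ and $1$.

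\begin{thm}[Reiteration, {\cite[Theorem 3.5.3]{BL}}]\label{reiteration}
Suppose that $B_0$ and $B_1$ are of classes $\theta_0\ne\theta_1$. For $0<\eta<1$ and $1\le p\le\infty$ we have $(B_0,B_1)_{\eta,p}=(A_0,A_1)_{(1-\eta)\theta_0+\eta\theta_1,\,p}$, with equivalent norms.
\end{thm}

\end{document}
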